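\documentclass[a4paper,12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\K{{\mathcal K}}
\def\HH{{\mathcal H}}
\def\CC{{\mathcal C}}
\def\Gb{{\overline G}}
\def\rk{{\mathrm{rank}\,}}
\def\vnt{{\,\overline\otimes\,}}
\newcommand{\qed}{\hfill $\Box$}
\newcommand{\ps}[2]{\langle{#1},{#2}\rangle}

\begin{document}

\title{The Rank of a Lattice is Determined by its von Neumann Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The estimates behind strong property (T) have been used to ask whether the von
Neumann algebra of a lattice in a semisimple group determines the rank of that
group. In this paper, we show that it does, over all local fields. More
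precisely, if the reduced $C^*$-algebra of a lattice in $H$ has a non zero
homomorphism to the von Neumann algebra of a discrete subgroup of $G$, then
$\rk H\leq\rk G$. As applications, the factors $L(PSL_n(\Z))$, $n\geq 2$, are
pairwise non isomorphic, and crossed products by arbitrary probability measure
preserving actions of lattices also determine the rank.
\end{abstract}

\tableofcontents

\section{Introduction}

Lafforgue \cite{laf08,laf09} and Liao \cite{liao} established strong Banach
property (T) for simple algebraic groups of rank at least two over a non
archimedean local field. Their proofs follow matrix coefficients to infinity in
the Weyl chamber of $SL_3$ or $Sp_4$, so they treat all ranks $\geq 2$ alike.
Lafforgue and de la Salle \cite{lds} turned such estimates into an obstruction
to approximation properties of the non commutative $L^p$ spaces of lattices, in
a range of $p$ that widens with the rank. One aim of this line of work is the
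following case of Connes' rigidity problem (see \cite{connes,hou,dls22}). Does
the von Neumann algebra of a lattice determine the rank of the ambient group?
In particular, are the factors $L(PSL_n(\Z))$ pairwise non isomorphic? In this
paper, we answer both questions positively.

We first fix the class of groups.

\begin{defi}
A semisimple group is a finite product $G=\prod_i{\bf G}_i(F_i)$, where $F_i$ is
a local field (archimedean or not, of any characteristic) and ${\bf G}_i$ is a
connected semisimple $F_i$-group. Its rank is the sum of the $F_i$-split ranks
of the ${\bf G}_i$.
\end{defi}

For a countable group $\Gamma$, we denote by $C^*_r(\Gamma)$ its reduced
$C^*$-algebra and by $L(\Gamma)$ its von Neumann algebra. By an action of
$\Gamma$ on $X$ we mean a measure preserving action on a standard probability
space. It need not be free or ergodic. When $X$ is a point, the crossed product
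$L^\infty(X)\rtimes\Gamma$ is $L(\Gamma)$. Our main result is the following.

\begin{thm}\label{main}
Let $G$ and $H$ be semisimple groups, $\Gamma$ a discrete subgroup of $G$ acting
on $X$, and $\Lambda$ a lattice in $H$. Suppose that for some $k\geq1$ there is
a non zero, not necessarily unital, $*$-homomorphism
$$\theta:C^*_r(\Lambda)\to M_k(\C)\otimes\big(L^\infty(X)\rtimes\Gamma\big).$$
Then $\rk H\leq\rk G$.
\end{thm}

The group $PSL_n(\Z)$ is a lattice in $PGL_n(\R)$, which has rank $n-1$. This
gives the first application.

\begin{cor}\label{psl}
The $\mathrm{II}_1$ factors $L(PSL_n(\Z))$, $n\geq2$, are pairwise non
isomorphic. For $m>n$, the factor $L(PSL_m(\Z))$ does not embed in any finite
amplification of $L(PSL_n(\Z))$.
\end{cor}

The same holds for $PSL_n(\mathbb F_q[t])$, or for any sequence of lattices of
distinct ranks. The second application concerns actions.

\begin{cor}\label{crossed}
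Let $\Gamma\subset G$ and $\Lambda\subset H$ be lattices in semisimple groups,
acting on $X$ and $Y$. If a non zero corner of a matrix algebra over
$L^\infty(X)\rtimes\Gamma$ is isomorphic to a corner of a matrix algebra over
$L^\infty(Y)\rtimes\Lambda$, then $\rk G=\rk H$.
\end{cor}

Indeed, a non zero direct summand of $L^\infty(Y)\rtimes\Lambda$ embeds in a
matrix algebra over the given corner, as one sees with the center valued trace.
So theorem \ref{main} applies, and it applies in the other direction as well.

\medskip
{\bf Remark 1.} Here is what was known. Cowling and Haagerup \cite{ch}
distinguished the lattices of the rank one groups $Sp(n,1)$ for different $n$,
and property (T) separates $n=2$ from $n\geq 3$ in corollary \ref{psl}. In
higher rank, the rank could be recovered from richer objects: from the orbit
equivalence relation of a free ergodic action, by Zimmer \cite{zimmer}, and from
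the inclusion of $L(\Gamma)$ in the crossed product by the Furstenberg boundary,
by Boutonnet and Houdayer (see \cite{hou}). The approach through $L^p$ spaces
needs positive approximation results. For $SL_3(\Z)$ such a result would
separate $n=3$ from large $n$ (see \cite{dls22}, and \cite{sl3} for recent work
on $SL_3$). For $SL_{2d-1}(\Z)$ it is tied to the Kakeya conjecture in dimension
$d$ \cite{dls26}. To our knowledge, it was not known that the factors
$L(PSL_n(\Z))$ fall into infinitely many isomorphism classes.

{\bf Remark 2.} We recover only the rank. Connes' conjecture predicts that
$L(\Gamma)$ determines $\Gamma$ itself, and we say nothing about lattices of
equal rank. For general groups with property (T) the conjecture fails, see
\cite{zhou}.

\medskip
The proof also gives a higher rank analogue of Ozawa's solidity theorems
\cite{oz04,oz06}.

\begin{thm}\label{commuting}
Let $\Gamma$ be a discrete subgroup of a semisimple group $G$, acting on $X$.
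Let $p$ be a non zero projection of
$M=M_k(\C)\otimes(L^\infty(X)\rtimes\Gamma)$. If $Q_1,\dots,Q_m$ are pairwise
commuting unital von Neumann subalgebras of $pMp$, none of which has a non zero
amenable direct summand, then $m\leq\rk G$.
\end{thm}

As for strong property (T), we go to infinity in a Weyl chamber, but we do it in
$H$ and in $G$ at the same time. The homomorphism $\theta$ attaches to each
$h\in H$ a unit vector, whose Fourier coefficients define a probability measure
on $\Gamma\subset G$. We let $h$ go to infinity along $\rk H$ singular
directions, one after the other. At each step the measure is forced into a
deeper stratum of a compactification of $G$, and this can happen at most
$\rk G$ times.

Several ingredients are borrowed. The combination of an amenable boundary action
with exactness is Ozawa's \cite{oz04}, and an induction on commuting subalgebras
appears for direct products in Ozawa and Popa \cite{op}. Central states on flag
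varieties, for von Neumann algebras of lattices, come from Boutonnet, Ioana and
Peterson \cite{bip}. Normal parts of boundary representations are used by Ding
and Peterson \cite{dp}, whose theory of biexactness is close to the case
$\rk G=1$. Inducing to $H$ and passing to centralizers of split tori goes back
to Margulis and Zimmer \cite{mar,zimmer}. The convexity argument of section 4 is
the one of Popa's intertwining theorem \cite{popa}. The new point is proposition
\ref{compare}, which allows one to continue the induction inside the Levi factor
of a boundary stratum.

The paper is organized as follows. In section 2, we state two lemmas on
algebraic groups and introduce the modules on which the induction runs. In
section 3, we reduce theorem \ref{main} to two propositions and a lemma, and
then prove them. Section 4 contains the proof of theorem \ref{commuting}. In
section 5, we prove the two lemmas of section 2 for arbitrary semisimple groups.

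\section{Boundary modules}

The first lemma describes the compactification of $G$ that we use.

\begin{lem}\label{compactification}
Let $G$ be a semisimple group of rank $s$. There exist a compact metrizable
space $\Gb$ with commuting continuous left and right actions of $G$, a map
$\iota:G\to\Gb$ equivariant for both actions, and closed bi-invariant subsets
$$\Gb=\Gb_0\supset\Gb_1\supset\dots\supset\Gb_s\supset\Gb_{s+1}=\emptyset$$
with the following property. Each $\Gb_j\setminus\Gb_{j+1}$ is a finite disjoint
union of relatively open bi-invariant subsets, called strata. For each stratum
$Z$ there exist a closed cocompact subgroup $P\subset G$, a closed amenable
normal subgroup $R$ of $P$, and Borel maps $q:Z\to G/P$ and $y:Z\to G/R$, such
that
\begin{itemize}
\item (i) $q(gzg')=gq(z)$ for any $g,g'\in G$ and $z\in Z$,
\item (ii) $y(gz)=gy(z)$, and $y(z)$ projects to $q(z)$,
\item (iii) $y$ maps compact sets to relatively compact sets.
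\end{itemize}
\end{lem}

For $G=PGL_n(F)$ one can take the closure of $G$ in
$\prod_{i=1}^{n-1}\mathbb P(\mathrm{End}\,\wedge^iF^n)$, with $\Gb_j$ the set
where at least $j$ components have rank one. Then $q(z)$ is the flag given by
the images of these components, and $R$ is the solvable radical of the parabolic
subgroup $P$.

The second lemma provides the singular directions in $H$.

\begin{lem}\label{tower}
Let $H$ be a semisimple group of rank $r$. There exist a locally compact group
$H_0$ with a proper continuous homomorphism $H_0\to H$, closed subgroups
$H_0\supset H_1\supset\dots\supset H_r$, and for $0\leq j<r$ a closed subgroup
$S_j\subset H_j$ and an element $a_j\in S_j$, such that
\begin{itemize}
\item (i) $a_j$ commutes with $H_{j+1}$, and $a_j^n\to\infty$,
\item (ii) $S_j$ contains a discrete free subgroup on two generators,
\item (iii) the matrix coefficients of any continuous unitary representation of
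$S_j$ without non zero invariant vector vanish at infinity.
\end{itemize}
\end{lem}

For $H=PGL_n(F)$, take $H_j=S_j=SL_{n-j}(F)$ in the lower right corner, and
$a_j=\mathrm{diag}(t^{n-j-1},t^{-1},\dots,t^{-1})$ with $|t|>1$.

Now we turn to operator algebras. Let $\Gamma\subset G$, $X$ and $k$ be as in
theorem \ref{main}. We write
$$M=M_k(L^\infty(X))\rtimes\Gamma,$$
with its canonical trace and unitaries $u_\gamma$. Choose a separable, unital,
$\Gamma$-invariant, weakly dense $C^*$-subalgebra of $L^\infty(X)$, and let $A$
be the algebra of $k\times k$ matrices over it. Then $A$ is nuclear, and
$B=A\rtimes_r\Gamma$ is weakly dense in $M$. The symbol $\odot$ denotes the
algebraic tensor product. We use two known facts.

\begin{itemize}
\item[(F1)] If $R\subset G$ is closed and amenable, the action of $\Gamma$ on
$G/R$ is topologically amenable. Hence, for any $C^*$-algebra $A'$ with an
action of $\Gamma$, the full and reduced crossed products of
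$C_0(G/R)\otimes A'$ by $\Gamma$ coincide (\cite{ad}, sections 2 and 5).
\item[(F2)] Suppose that $M$ and a von Neumann algebra $\CC$ have commuting
normal representations on a Hilbert space. If the product map is continuous on
$B\odot\CC$ for the minimal tensor norm, then the same holds on $M\odot\CC$
(\cite{bo}, lemma 9.2.9 and theorem 9.3.1).
\end{itemize}

Fact (F2) requires $B$ to be exact. This is the case because $\Gamma$ acts
amenably on the compact quotient of $G$ by a minimal parabolic subgroup, so that
$\Gamma$ is exact, and because $A$ is nuclear.

Let $D$ be an auxiliary von Neumann algebra with a faithful normal tracial
state. We do not assume it separable. Put $N=D\vnt M$, and let $N_0$ be the
weakly dense $*$-subalgebra generated by $D$, $A$ and the $u_\gamma$. An
$N$-bimodule is a Hilbert space with commuting \emph{normal} left and right
actions of $N$.

We will also meet Hilbert spaces $\K$ which only carry commuting unital left and
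right $*$-actions of $N_0$. There is then a largest subspace $e_l\K$ on which
the left action extends normally to $N$, and the projection $e_l$ is central in
the von Neumann algebra generated by the left action. We define $e_r$ in the
same way on the right. The projections $e_l$ and $e_r$ commute with each other
and with both actions, and
$$\K^{nor}=e_le_r\K$$
is an $N$-bimodule. A vector $\xi\in\K$ is \emph{left bounded} if
$\|x\xi\|\leq c\|x\|_2$ for some constant $c$ and all $x\in N_0$. In that case
$x\mapsto x\xi$ extends to an intertwiner $L^2(N)\to\K$, so $\xi\in e_l\K$ and
the inequality holds for all $x\in N$. Right bounded vectors are defined
similarly, and \emph{bounded} means left and right bounded. Bounded vectors lie
in $\K^{nor}$.

\begin{defi}\label{module}
A boundary module is a Hilbert space $\K$ with commuting unital left and right
$*$-actions of $N_0$, and a spectral measure $E$ on $\Gb$, such that $E$
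commutes with the left and right actions of $D$ and $A$, and
$$u_\gamma\big(E(Y)\eta\big)u_{\gamma'}=E(\gamma Y\gamma')(u_\gamma\eta u_{\gamma'})$$
for any $\gamma,\gamma'\in\Gamma$, any $\eta\in\K$ and any Borel set
$Y\subset\Gb$.
\end{defi}

The basic example is
$L^2(N)=\bigoplus_\gamma L^2\big(D\vnt M_k(L^\infty(X))\big)u_\gamma$, where
$E(Y)$ projects on the summands with $\iota(\gamma)\in Y$. In any boundary
module, if $Y$ is bi-invariant, then $E(Y)$ commutes with both actions of $N_0$,
hence with their normal extensions. For other sets $Y$, the projection $E(Y)$
need not preserve $\K^{nor}$.

\begin{defi}\label{depth}
Let $p\in M$ be a non zero projection. A subset $W\subset pNp$ has depth at
least $j$ if there exist a boundary module and a non zero bounded vector $\xi$
in it such that
$$\xi=p\xi p=E(\Gb_j)\xi\quad\text{and}\quad w\xi=\xi w\ \text{ for any }w\in W.$$
We call $\xi$ a witness.
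\end{defi}

Any $W$ has depth at least $0$, with witness $p\in L^2(N)$. Since $\Gb_{s+1}$ is
empty, no $W$ has depth at least $s+1$, where $s=\rk G$.

\begin{defi}\label{tempered}
Let $\HH$ be an $N$-bimodule, and $\CC$ the von Neumann algebra on $\HH$
generated by the left action of $D$ and the right action of $N$. We say that
$\HH$ is tempered if
$$\Big\|\sum_ix_ic_i\Big\|_{\mathcal L(\HH)}\leq\Big\|\sum_ix_i\otimes c_i\Big\|_{\min}$$
for any finite families $x_i\in M$, acting on the left, and $c_i\in\CC$.
\end{defi}

A finite direct sum of tempered bimodules is tempered.

\section{Proof of theorem \ref{main}}

The proof rests on two propositions. The first one says that the depth increases
when the mass of a witness can be pushed out of the current strata.

\begin{prop}\label{limit}
Let $W\subset pNp$ have depth at least $j\leq s$, with witness $\xi$. Let
$(w_n)$ be unitaries of $pNp$ such that $\|E(C)w_n\xi\|\to0$ for any compact set
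$C\subset\Gb_j\setminus\Gb_{j+1}$. Then the set of elements of $W$ which commute
with all the $w_n$ has depth at least $j+1$.
\end{prop}

The second one bounds the mass that stays behind by a coefficient of a tempered
bimodule.

\begin{prop}\label{compare}
Let $\K$ be a boundary module and $C\subset\Gb_j\setminus\Gb_{j+1}$ a compact
set. There exist a tempered $N$-bimodule $\HH$ and bounded operators
$J,J':\K\to\HH$, commuting with the left and right actions of $D$, such that the
following holds. For any bounded vector $\xi\in\K$ and any $w\in N$ with
$w\xi=\xi w$,
$$\|E(C)w\xi\|^2\leq\ps{w(J\xi)}{(J'\xi)w}.$$
\end{prop}

To apply them, we induce $\theta$ from $\Lambda$ to $H$. Let $p=\theta(1)$, and
write $\theta(\delta)$ for the image of $\delta\in\Lambda$. Choose a Borel
fundamental domain $\Omega\subset H$ for $H/\Lambda$, with Haar measure of mass
$1$. For $h\in H$ and $x\in\Omega$, write
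$$hx=(h\cdot x)\,c(h,x),\qquad h\cdot x\in\Omega,\ c(h,x)\in\Lambda.$$
This defines a measure preserving action on $\Omega$, and
$c(hh',x)=c(h,h'\cdot x)c(h',x)$. We take
$$D=L^\infty(\Omega)\rtimes H,$$
where $H$ is regarded as a discrete group, and denote the canonical unitaries by
$v_h$. Let $b_h\in L^\infty(\Omega)\vnt pMp$ be the function
$x\mapsto\theta(c(h,x))$, and put
$$w_h=v_hb_h.$$
By the cocycle identity, $h\mapsto w_h$ is a homomorphism from $H$ to the
unitary group of $pNp$. The set where $c(h,\cdot)\neq1$ is
$\Omega\setminus h^{-1}\Omega$, and translations are continuous on $L^1(H)$.
Therefore
\begin{equation}\label{small}
\|b_h-p\|_2\to0\quad\text{when }h\to1.
\end{equation}

\begin{lem}\label{gap}
Let $\HH$ be a tempered $N$-bimodule, and let $\sigma$ be the unitary
representation of the abstract group $H$ on $p\HH p$ given by
$\sigma(h)\eta=w_h\eta w_h^*$. Then no non zero vector is fixed by a discrete
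free subgroup of $H$ on two generators.
\end{lem}

{\bf Proof of theorem \ref{main} assuming propositions \ref{limit},
\ref{compare} and lemma \ref{gap}:} Let $r=\rk H$, and let $H_j,S_j,a_j$ be as
in lemma \ref{tower}. For $h\in H_0$ we write $w_h,v_h,b_h$ for the elements
attached to its image in $H$. We show by induction on $j\leq r$ that
$$W_j=\{w_h:h\in H_j\}\ \text{ has depth at least }j.$$
The case $j=r$ then gives $r\leq s$.

The case $j=0$ is clear. Let $j<r$, and let $\xi\in\K$ be a witness for $W_j$.
In particular $j\leq s$. Put $a=a_j$. The unitaries $w_{a^n}$ commute with
$W_{j+1}$, so by proposition \ref{limit} it suffices to prove that
$\|E(C)w_{a^n}\xi\|\to0$ for any compact set $C\subset\Gb_j\setminus\Gb_{j+1}$.

Let $\HH,J,J'$ be given by proposition \ref{compare}, and put $\zeta=p(J\xi)p$
and $\zeta'=p(J'\xi)p$. Since $w_{a^n}\in W_j$, we have
\begin{equation}\label{coefficient}
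\|E(C)w_{a^n}\xi\|^2\leq\ps{\sigma(a^n)\zeta}{\zeta'}.
\end{equation}

We claim that $h\mapsto\sigma(h)\zeta'$ is continuous on $S_j$. For $h\in S_j$,
the relation $w_h\xi=\xi w_h$ reads $v_h^*\xi v_h=b_h\xi b_h^*$. By
\eqref{small}, this vector tends to $\xi$ when $h\to1$. The operator $J'$ and
the projection $p$ commute with the actions of $D$, so that
$\|v_h\zeta'v_h^*-\zeta'\|\to0$. Moreover $b_h\zeta'b_h^*\to\zeta'$, by
\eqref{small} and the normality of $\HH$. Hence
$$\|\sigma(h)\zeta'-\zeta'\|\leq\|b_h\zeta'b_h^*-\zeta'\|+\|v_h\zeta'v_h^*-\zeta'\|\to0,$$
which proves the claim.

So $\sigma$ is a continuous representation of $S_j$ on the closed span of
$\sigma(S_j)\zeta'$. The free group of lemma \ref{tower} (ii) maps
isomorphically onto a discrete subgroup of $H$, because $H_0\to H$ is proper. By
lemma \ref{gap}, our representation has no non zero invariant vector. We may
replace $\zeta$ by its projection on the span, and lemma \ref{tower} (iii) shows
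that the right hand side of \eqref{coefficient} tends to $0$. \qed

\medskip
We now prove the two propositions and the lemma.

\medskip
{\bf Proof of proposition \ref{limit}:} Put $\xi_n=w_n\xi$. These vectors are
bounded with the same constants as $\xi$. They have the same norm as $\xi$, and
they satisfy $\xi_n=p\xi_np=E(\Gb_j)\xi_n$.

Let $\K'$ be the Hilbert space ultrapower of $\K$ along a free ultrafilter. The
algebras $N_0$ (on both sides) and $C(\Gb)$ act coordinatewise on $\K'$. Let
$E'$ be the spectral measure of this representation of $C(\Gb)$. The relations
of definition \ref{module} can be tested on continuous functions, so $\K'$ is a
boundary module.

The vector $\xi'=(\xi_n)_n$ is non zero and bounded. Approximating $x\in N$ by
elements of $N_0$ in $\|\cdot\|_2$, and using that the bounds are uniform in
$n$, we get
$$x\xi'=(x\xi_n)_n\quad\text{and}\quad\xi'x=(\xi_nx)_n\quad\text{for any }x\in N.$$
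Thus $\xi'=p\xi'p$. If $x\in W$ commutes with the $w_n$, then
$x\xi_n=w_nx\xi=\xi_nx$, and so $x\xi'=\xi'x$.

Finally, let $f\in C(\Gb)$ have support disjoint from $\Gb_{j+1}$. Then
$C=\mathrm{supp}(f)\cap\Gb_j$ is a compact subset of $\Gb_j\setminus\Gb_{j+1}$,
and
$$\Big\|\Big(\int f\,dE\Big)\xi_n\Big\|\leq\|f\|_\infty\|E(C)\xi_n\|\to0.$$
Hence $\xi'=E'(\Gb_{j+1})\xi'$. \qed

\medskip
{\bf Proof of proposition \ref{compare}:} The set $C$ is a finite disjoint union
of compact subsets of strata. Taking direct sums, we may assume that $C$ lies in
one stratum $Z$. The projection $E(Z)$ commutes with both actions, so we may
also replace $\K$ by $E(Z)\K$ and $\xi$ by $E(Z)\xi$.

\emph{Step 1: the twisted module.} Let $P,R,q,y$ be as in lemma
\ref{compactification}. The group $L=P/R$ acts on the right of $G/R$, simply
transitively on the fibers over $G/P$. Choose a Borel section $\tau:G/P\to G$
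with relatively compact image, and define a Borel map $\kappa:Z\to L$ by
$$y(z)=\tau(q(z))\,\kappa(z).$$
By (iii) of lemma \ref{compactification}, $\kappa(C)$ is relatively compact. By
(i) and (ii),
\begin{equation}\label{levi}
\kappa(gz)\kappa(z)^{-1}=\tau(gq(z))^{-1}\,g\,\tau(q(z))R\in L.
\end{equation}
The important point is that the right hand side depends on $z$ only through
$q(z)$. So it is invariant under the \emph{right} action of $G$ on $Z$.

Let $\widetilde\K=\K\otimes L^2(L)$, and let $\lambda_L$ be the left regular
representation of $L$. For a bounded weakly Borel function
$T:Z\to\mathcal L(L^2(L))$, we denote by $\int T\,dE$ the operator on
$\widetilde\K$ such that
$$\Big\langle\Big(\int T\,dE\Big)(\eta\otimes\varphi),\eta'\otimes\varphi'\Big\rangle
=\int_Z\ps{T(z)\varphi}{\varphi'}\,d\ps{E(z)\eta}{\eta'}.$$
The map $T\mapsto\int T\,dE$ is a $*$-homomorphism, as one sees by decomposing
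$\K$ into cyclic subspaces for $E$. Consider the unitary
$$U=\int\lambda_L(\kappa(z))\,dE(z).$$
We let $N_0$ act on the right of $\widetilde\K$ through the first factor, and on
the left by
$$\pi(x)=U(x\otimes1)U^*.$$
For $x$ in $D$ or $A$, we have $\pi(x)=x\otimes1$. For $\gamma\in\Gamma$, the
covariance of $E$ gives
\begin{equation}\label{twist}
\pi(u_\gamma)=(u_\gamma\otimes1)\int\lambda_L\big(\kappa(\gamma z)\kappa(z)^{-1}\big)\,dE(z).
\end{equation}
The integrand is right invariant by \eqref{levi}, so $\pi$ commutes with the
right action. Let $e_l,e_r$ be the normal projections for these two actions. We
define
$$\HH=\widetilde\K^{nor}=e_le_r\widetilde\K.$$

\emph{Step 2: $\HH$ is tempered.} For $f\in C_0(G/R)$ and $z\in Z$, let $m_f(z)$
be the multiplication operator on $L^2(L)$ by the function
$l\mapsto f(\tau(q(z))l)$. Then $\Phi(f)=\int m_f\,dE$ is a non degenerate
representation of $C_0(G/R)$ on $\widetilde\K$. It commutes with $\pi(D)$ and
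$\pi(A)$. It commutes with the right action, because $m_f(z)$ depends only on
$q(z)$. By \eqref{levi} and \eqref{twist},
$$\pi(u_\gamma)\Phi(f)\pi(u_\gamma)^*=\Phi\big(f(\gamma^{-1}\,\cdot\,)\big).$$

Let $\widetilde\CC$ be the von Neumann algebra generated by $\pi(D)$ and the
right action. It commutes with $\Phi$, with $\pi(A)$ and with the
$\pi(u_\gamma)$. As $C_0(G/R)$ and $A$ are nuclear, we obtain a covariant
representation of $C_0(G/R)\otimes A\otimes\widetilde\CC$ and $\Gamma$, where
$\Gamma$ acts trivially on $\widetilde\CC$. By (F1) it defines a non degenerate
representation of the reduced crossed product. The multiplier algebra of the
latter contains
$$(A\otimes\widetilde\CC)\rtimes_r\Gamma=B\otimes_{\min}\widetilde\CC.$$
So the product map is continuous on $B\odot\widetilde\CC$ for the minimal norm.

The subspace $\HH$ is invariant under $\pi(B)$ and $\widetilde\CC$. Restriction
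to $\HH$ is a normal homomorphism from $\widetilde\CC$ onto the algebra $\CC$ of
definition \ref{tempered}, so it identifies $\CC$ with a direct summand of
$\widetilde\CC$. Hence the product map $B\odot\CC\to\mathcal L(\HH)$ is
continuous for the minimal norm. The action of $M$ on $\HH$ is normal, and (F2)
shows that $\HH$ is tempered.

\emph{Step 3: the inequality.} Choose non negative functions
$\varphi,\varphi'\in C_c(L)$ such that
$\ps{\lambda_L(l)\varphi}{\varphi'}\geq1$ for any $l\in\kappa(C)$. We put
$$J\eta=e_le_rU(\eta\otimes\varphi),\qquad J'\eta=e_le_r(\eta\otimes\varphi').$$
Both operators commute with the left and right actions of $D$.

Let $\xi$ and $w$ be as in the statement. The vector $U(\xi\otimes\varphi)$ is
left bounded, so it lies in $e_l\widetilde\K$, and the normal extension of $\pi$
to $w$ maps it to $U(w\xi\otimes\varphi)$. The vector $\xi\otimes\varphi'$ is
right bounded, so it lies in $e_r\widetilde\K$, and the right action of $w$ maps
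it to $\xi w\otimes\varphi'$. Each of $e_l,e_r$ commutes with both normal
extensions. It follows that
$$w(J\xi)=e_r\,U(w\xi\otimes\varphi),\qquad(J'\xi)w=e_l(\xi w\otimes\varphi').$$
Now $U(w\xi\otimes\varphi)$ is fixed by $e_l$, and $\xi w\otimes\varphi'$ is
fixed by $e_r$. So the two projections can be dropped in the scalar product.
Using $\xi w=w\xi$, we get
\begin{align*}
\ps{w(J\xi)}{(J'\xi)w}&=\ps{U(w\xi\otimes\varphi)}{w\xi\otimes\varphi'}\\
&=\int_Z\ps{\lambda_L(\kappa(z))\varphi}{\varphi'}\,d\ps{E(z)w\xi}{w\xi}.
\end{align*}
The integrand is non negative, and at least $1$ on $C$. The inequality follows.
\qed

\medskip
{\bf Proof of lemma \ref{gap}:} Let $\mathbb F\subset H$ be a discrete free
group on two generators, and let $\Sigma$ consist of the generators and their
inverses. It suffices to prove that
\begin{equation}\label{kesten}
\Big\|\sum_{h\in\Sigma}\sigma(h)\Big\|\leq2\sqrt3<4.
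\end{equation}

For $h\in\Sigma$ and $\delta\in\Lambda$, let
$\chi_{h,\delta}\in L^\infty(\Omega)$ be the indicator function of
$\{x:c(h,x)=\delta\}$. Define $c_{h,\delta}\in\CC$ by
$c_{h,\delta}\eta=v_h\chi_{h,\delta}\,\eta\,w_h^*$. Then
$\sigma(h)=\sum_\delta\theta(\delta)c_{h,\delta}$ on $p\HH p$, and the sum
converges strongly because $\HH$ is normal. Let $I\subset\Lambda$ be finite.
Since $\HH$ is tempered and $\theta$ is a $*$-homomorphism of $C^*_r(\Lambda)$,
\begin{equation}\label{truncation}
\Big\|\sum_{h\in\Sigma}\sum_{\delta\in I}\theta(\delta)c_{h,\delta}\Big\|
\leq\Big\|\sum_{h\in\Sigma}T_h\Big\|,\quad\text{where }
T_h=\sum_{\delta\in I}\lambda_\Lambda(\delta)\otimes c_{h,\delta}
\end{equation}
acts on $\ell^2(\Lambda)\otimes\HH$. For fixed $h$ the projections
$\chi_{h,\delta}$ are orthogonal, so $T_h$ is a contraction.

Identify $\Omega\times\Lambda$ with $H$ by $(x,\delta)\mapsto x\delta$. The left
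translation by $h$ becomes $(x,\delta)\mapsto(h\cdot x,c(h,x)\delta)$. The
algebra $L^\infty(H)=\ell^\infty(\Lambda)\vnt L^\infty(\Omega)$ acts normally on
$\ell^2(\Lambda)\otimes\HH$, through the left action of $D$. The definition of
$T_h$ shows that
$$T_hf=f(h^{-1}\,\cdot\,)\,T_h\quad\text{for any }f\in L^\infty(H).$$

Let $Y$ be a Borel fundamental domain for the left action of $\mathbb F$ on $H$,
and let $\Pi_g$ be the projection given by the indicator function of $gY$, for
$g\in\mathbb F$. These projections are orthogonal with sum $1$, and
$\Pi_{g}T_h=T_h\Pi_{h^{-1}g}$. So for any vector $\eta$,
$$\Big\|\Pi_g\sum_{h\in\Sigma}T_h\eta\Big\|\leq\sum_{h\in\Sigma}\|\Pi_{h^{-1}g}\eta\|.$$
We take the $\ell^2$ norm in $g$. The adjacency operator of the $4$-regular tree
has norm $2\sqrt3$, so the right hand side of \eqref{truncation} is at most
$2\sqrt3$. Letting $I$ increase to $\Lambda$, we get \eqref{kesten}. \qed

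\section{Proof of theorem \ref{commuting}}

In this section we take $D=\C$, so that $N=M$. We use the following form of
Connes' characterization of amenability (lemma 2.2 in \cite{haa}). A finite von
Neumann algebra $Q$ is amenable if
$$\Big\|\sum_{i=1}^nzv_i\otimes(zv_i^*)^{op}\Big\|_{Q\otimes_{\min}Q^{op}}=n$$
for any non zero central projection $z$ and any unitaries $v_1,\dots,v_n$ of
$Q$.

\begin{lem}\label{central}
Let $\HH$ be a tempered $M$-bimodule, and $Q\subset pMp$ a unital von Neumann
subalgebra without non zero amenable direct summand. Then for any
$\zeta,\zeta'\in p\HH p$, the infimum of $\mathrm{Re}\,\ps{v\zeta v^*}{\zeta'}$
over the unitaries $v$ of $Q$ is at most $0$.
\end{lem}

{\bf Proof:} Suppose that the infimum is positive. Let $\eta$ be the element of
smallest norm in the closed convex hull of the vectors $v\zeta v^*$. Then
$\eta\neq0$, and by uniqueness $v\eta v^*=\eta$ for any unitary $v$ of $Q$. Let
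$z_0$ be the smallest central projection of $Q$ with $z_0\eta=\eta$. For any non
zero central projection $z\leq z_0$, the vector $z\eta$ is non zero and
$$\sum_{i=1}^nzv_i(z\eta)zv_i^*=n\,z\eta.$$
As $\HH$ is tempered, the criterion above shows that $Qz_0$ is amenable. This is
a contradiction. \qed

\medskip
{\bf Proof of theorem \ref{commuting}:} Let
$W_j=\{p\}\cup Q_{j+1}\cup\dots\cup Q_m$. We show by induction on $j\leq m$ that
$W_j$ has depth at least $j$, which gives $m\leq\rk G$.

Let $j<m$, and let $\xi$ be a witness for $W_j$. The space
$\Gb_j\setminus\Gb_{j+1}$ is locally compact and second countable. Choose
compact sets $C_n$ in it such that any compact subset is contained in $C_n$ for
large $n$. By proposition \ref{compare} and lemma \ref{central}, there is a
unitary $w_n\in Q_{j+1}$ with $\|E(C_n)w_n\xi\|\leq1/n$. These unitaries commute
with $W_{j+1}$, so proposition \ref{limit} shows that $W_{j+1}$ has depth at
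least $j+1$. \qed

\section{The two lemmas for arbitrary semisimple groups}

It remains to prove lemmas \ref{compactification} and \ref{tower}. We use the
structure theory of \cite{bt,brt}, summarized in chapter I of \cite{mar}.

Let $G=\prod_i{\bf G}_i(F_i)$. Choose a maximal split torus and a system of
simple relative roots in each factor. Let $T$ be the product of the groups of
rational points of these tori, and $\Delta$ the disjoint union of the sets of
simple roots, so that $|\Delta|=s$. For $\Theta\subset\Delta$, let
$P_\Theta=L_\Theta U_\Theta$ and $P^-_\Theta=L_\Theta U^-_\Theta$ be the groups
of rational points of the opposite standard parabolic subgroups whose common
Levi factor has simple roots $\Theta$. Let $T_\Theta\subset T$ be the group of
rational points of the split central torus of this Levi factor. We recall three
facts.
\begin{itemize}
\item[(a)] $G/P_\Theta$ is compact, and $P_{\Delta\setminus\{\alpha\}}$ is a
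maximal subgroup of $G$ for any $\alpha\in\Delta$. The same holds for the
opposite subgroups.
\item[(b)] (Cartan decomposition.) There is a compact set $K\subset L_\Theta$
such that
$L_\Theta=K\{t\in T:|\alpha(t)|\geq1\text{ for }\alpha\in\Theta\}K$. This
applies to $L_\Delta=G$.
\item[(c)] A subset of $T$ on which $\log|\alpha|$ is bounded for each
$\alpha\in\Theta$ is relatively compact modulo $T_\Theta$.
\end{itemize}

{\bf Proof of lemma \ref{compactification}:} The space that we construct is a
form of the classical compactifications of Satake and De Concini--Procesi.

Let $\alpha\in\Delta$ be a root of ${\bf G}_i$. Let $\mathfrak u$ be the Lie
algebra of the unipotent radical of the corresponding maximal parabolic subgroup
of ${\bf G}_i$, and $d=\dim\mathfrak u$. Let $V_\alpha$ be the subrepresentation
of $\wedge^d\mathrm{Lie}({\bf G}_i)$ generated by the line $\wedge^d\mathfrak u$,
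and let $\chi_\alpha$ be the weight of this line. The line is stable under the
parabolic subgroup, so $V_\alpha$ is spanned by its translates under the
opposite unipotent radical. Hence the weight space of $\chi_\alpha$ is this
line, and every other weight has the form
$$\chi_\alpha-\sum_{\beta\in\Delta}n_\beta\beta,\qquad n_\beta\geq0,\quad n_\alpha\geq1.$$
The reflection in $\alpha$ maps $\chi_\alpha$ to a weight
$\chi_\alpha-m_\alpha\alpha$ with $m_\alpha>0$. By (a), the stabilizer of the
line in $G$ is $P_{\Delta\setminus\{\alpha\}}$, and the stabilizer of the sum of
the other weight spaces is $P^-_{\Delta\setminus\{\alpha\}}$.

Let $\iota$ be the natural map from $G$ to
$\prod_\alpha\mathbb P(\mathrm{End}\,V_\alpha)$, and $\Gb$ the closure of its
image. Let $\Gb_j$ be the set of points of $\Gb$ having at least $j$ components
of rank one. It is closed and bi-invariant, and $\Gb_{s+1}$ is empty.

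For $\Theta\subset\Delta$, let $V_\alpha^\Theta$ be the sum of the weight spaces
of $V_\alpha$ for which $n_\beta=0$ whenever $\beta\notin\Theta$. Let $e_\Theta$
be the point whose components are the projections on the $V^\Theta_\alpha$ along
the other weight spaces. Its component of index $\alpha$ has rank one if and
only if $\alpha\notin\Theta$. By considering weights, we see that $L_\Theta$
commutes with $e_\Theta$, that $ue_\Theta=e_\Theta$ for $u\in U_\Theta$, and
that $e_\Theta u=e_\Theta$ for $u\in U^-_\Theta$.

If $t_n\in T_\Theta$ and $|\alpha(t_n)|\to\infty$ for all $\alpha\notin\Theta$,
then $\iota(t_n)\to e_\Theta$. By (b) and (c), any sequence in $G$ has a
subsequence of the form $g_nt_ng_n'$, with $t_n$ of this kind for some $\Theta$,
and with $g_n,g_n'$ convergent. So $\Gb$ is the disjoint union of the sets
$$Z_\Theta=Ge_\Theta G.$$
If $|\Delta\setminus\Theta|=j$, then $Z_\Theta$ is the subset of $\Gb_j$ where
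the components of index $\alpha\in\Theta$ have rank at least two. This subset is
open in $\Gb_j$. The $Z_\Theta$ are our strata.

Fix $Z=Z_\Theta$, and put $P=P_\Theta$ and $R=\{g\in G:ge_\Theta=e_\Theta\}$.
The group $R$ is the kernel of the action of $P$ on
$\prod_\alpha\mathbb P(V_\alpha^\Theta)$. So it is closed and normal in $P$, and
it contains $T_\Theta U_\Theta$. Write an element of $R\cap L_\Theta$ as
$g\,t\,g'$ with $g,g'\in K$, as in (b). Then the image of $t$ in each
$PGL(V_\alpha^\Theta)$ lies in a fixed compact set. For $\alpha\in\Theta$, the
space $V^\Theta_\alpha$ contains the weights $\chi_\alpha$ and
$\chi_\alpha-m_\alpha\alpha$, so $\log|\alpha(t)|$ is bounded. By (c),
$R/T_\Theta U_\Theta$ is compact. Since $T_\Theta U_\Theta$ is solvable, $R$ is
amenable.

The images of the rank one components of $z\in Z$ define a continuous map
$q:Z\to G/P$, with $q(ge_\Theta g')=gP$. This gives (i). Their kernels define a
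continuous map $q':Z\to G/P^-_\Theta$, with
$q'(ge_\Theta g')=g'^{-1}P^-_\Theta$. The fiber of $q'$ over the base point is
$Ge_\Theta P^-_\Theta=Ge_\Theta$. It is closed in $Z$, hence locally compact,
and so the orbit map $G/R\to Ge_\Theta$ is a homeomorphism. Choose a Borel
section $\tau':G/P_\Theta^-\to G$ with relatively compact image, and put
$$y(z)=z\,\tau'(q'(z))\in Ge_\Theta\simeq G/R.$$
Since $q'$ is left invariant and $q$ is right invariant, (ii) holds. If
$C\subset Z$ is compact, then $y(C)$ is contained in the intersection of a
compact subset of $Z$ with the closed set $Ge_\Theta$. This gives (iii). \qed

\medskip
{\bf Proof of lemma \ref{tower}:} Let $H_0$ be the product of the groups of
rational points of the simply connected coverings of the factors of $H$. The map
$H_0\to H$ is proper, since it comes from finite morphisms.

Suppose that $H_j$ has been constructed, as a product of groups of rational
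points of simply connected semisimple groups, and that it has rank $r-j>0$. Then
$H_j$ has a direct factor $S_j={\bf S}(F)$, where ${\bf S}$ is simply connected,
almost $F$-simple and $F$-isotropic. Let ${\bf L}$ be a Levi factor of a maximal
proper parabolic $F$-subgroup of ${\bf S}$. Its center contains a split torus of
dimension one. Let $a_j$ be the image of an element of $F^*$ of absolute value
$>1$ under a non trivial cocharacter of this torus. The derived group ${\bf L}'$
is simply connected and semisimple, and its $F$-rank is one less than that of
${\bf S}$. We obtain $H_{j+1}$ from $H_j$ by replacing the factor $S_j$ with
${\bf L}'(F)$. It has rank $r-j-1$, and (i) holds.

By theorem 7.2 in \cite{bt}, there is a homomorphism $SL_2\to{\bf S}$ over $F$
with finite kernel. The image of a Schottky subgroup of $SL_2(F)$ gives (ii).
Statement (iii) is the theorem of Howe and Moore \cite{hm} for the group
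${\bf S}(F)$. \qed

\end{document}
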